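# Covers of topological full groups and of their subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benli and Özdemir proved that every finitely presented group mapping onto the derived topological full group $[[T]]'$ of an infinite minimal subshift contains a non-abelian free group. We replace "finitely presented" by "of type $FP_2$", and $[[T]]'$ by any subgroup of $[[T]]$ that is not virtually abelian. It follows that every finitely presented subgroup of $[[T]]$ is virtually abelian, which answers a question of Cornulier. We also prove that every group of type $FP_2$ mapping onto $[[T]]'$ maps onto $E_n(R)$, for every finitely generated ring $R$ and infinitely many $n$, and is therefore SQ-universal. Finally, we prove a Tits alternative for finitely presented groups of interval exchanges.

## 1. Introduction

Let $T$ be a homeomorphism of a Cantor set $X$. The *topological full group* $[[T]]$ consists of the homeomorphisms of $X$ that are locally powers of $T$. A *cover* of a group is a group mapping onto it. We write $F_2$ for the free group of rank two.

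### Known results

If $T$ is minimal, then $[[T]]$ is amenable (Juschenko–Monod [JM]). It is also locally embeddable into finite groups (Grigorchuk–Medynets [GM]), so its finitely presented subgroups are residually finite. For an infinite minimal subshift, $[[T]]'$ is simple and finitely generated but not finitely presented (Matui [M]).

Benli, Grigorchuk and de la Harpe [BGH] asked whether $[[T]]'$ has an amenable finitely presented cover. The best previous result is the following answer.

> **Theorem (Benli–Özdemir [BÖ]).** For an infinite minimal subshift, every finitely presented cover of $[[T]]'$ contains $F_2$.

Results on covers were also known for some special subgroups of full groups. Covers of type $FP_2$ of lamplighter groups contain $F_2$ (Bieri–Strebel [BS]). The Grigorchuk groups of intermediate growth embed in full groups [MB], and their finitely presented covers are large [GH, BGH]. Le Boudec and Matte Bon [LM] obtained restrictions on solvable subgroups. Cornulier [C, Question (2b)] asked whether every finitely presented subgroup of $[[T]]'$ is elementary amenable.

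### New results

In this paper, *type $FP_2$* means type $FP_2$ over some non-zero commutative ring $\Bbbk$. That is, $G=F/K$ with $F$ free of finite rank and $K_{\rm ab}\otimes\Bbbk$ finitely generated over $\Bbbk G$. Finitely presented groups have this property.

Call $(X,T)$ *admissible* if its aperiodic points are dense and no clopen set $C$ satisfies $TC\subsetneq C$. Any Cantor system with a dense forward orbit is admissible, because a forward orbit visits a set $C\setminus TC$ of this kind at most once. This includes all minimal Cantor systems and all infinite irreducible shifts of finite type.

**Theorem A.** *Let $(X,T)$ be admissible, let $G$ be of type $FP_2$, and let $\rho:G\to[[T]]$ be any homomorphism. If $\rho(G)$ is not virtually abelian, then $G$ has a finite-dimensional unitary representation whose image contains $F_2$. In particular $G$ contains $F_2$.*

This determines exactly which subgroups of $[[T]]$ satisfy the conclusion of [BÖ].

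**Corollary.** *Let $(X,T)$ be a minimal Cantor system and let $\Gamma\le[[T]]$ be finitely generated. The following are equivalent.*

1. *$\Gamma$ is virtually abelian.*
2. *$\Gamma$ is finitely presented.*
3. *$\Gamma$ is of type $FP_2$.*
4. *$\Gamma$ has an amenable finitely presented cover.*
5. *$\Gamma$ has a cover of type $FP_2$ that does not contain $F_2$.*

*Proof.* Since $\Gamma$ is amenable [JM], we have (1)⇒(2)⇒(3)⇒(5) and (2)⇒(4)⇒(5). Theorem A gives (5)⇒(1). ∎

Thus Cornulier's question on finitely presented subgroups has a positive answer, with "virtually abelian" in place of "elementary amenable". Also, $[[T]]'$ is not of type $FP_2$ over any non-zero commutative ring.

Problem 1.3 of [BGH] asks for a group of intermediate growth with a finitely presented cover not containing $F_2$. By the Corollary, no subgroup of such a full group is an example. This rules out Nekrashevych's simple groups of intermediate growth [N].

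For $[[T]]'$ itself we obtain a much stronger conclusion. For a unital associative ring $R$, let $E_n(R)$ be the group generated by the elementary $n\times n$ matrices.

**Theorem B.** *Let $(X,T)$ be an infinite minimal subshift and let $G$ be a cover of $[[T]]'$ of type $FP_2$. For every finitely generated unital ring $R$, there are infinitely many $n$ such that $G$ maps onto $E_n(R)$.*

*Consequently $G$ maps onto $SL_n(\mathbb Z)$ for infinitely many $n$, and every countable group embeds in a quotient of $G$ that has property (T). In particular $G$ is SQ-universal.*

The method also applies to the group $\mathrm{IET}$ of interval exchange transformations of $[0,1)$.

**Theorem C.** *Let $G$ be finitely presented and let $\rho:G\to\mathrm{IET}$ be a homomorphism. If $\rho(G)$ is not virtually abelian, then $G$ has a finite-dimensional unitary representation whose image contains $F_2$. In particular, every finitely presented subgroup of $\mathrm{IET}$ is virtually abelian or contains $F_2$.*

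Finitely presented subgroups of $\mathrm{IET}$ were known to be residually finite [DFG]. Whether $\mathrm{IET}$ contains $F_2$ is an open question of Katok (see [G]).

Theorems A and C are one-dimensional phenomena. The infinite finitely presented simple amenable group of [O] consists of polygon exchanges and is built from a minimal $\mathbb Z^2$-action. We do not decide whether the covers in Theorem B must be large.

### Method

As in [M, GM, BÖ], finitely many relations see only a finite graph approximating $(X,T)$. The new step is to let the strands passing through a vertex of this graph be mixed by an invertible *matrix*. This produces families of linear representations of the cover.

- Polynomial families handle the $FP_2$ hypothesis (Section 2).
- Orthogonal families give Theorem A (Section 3).
- A single transvection gives Theorem B (Section 4).

The results of [BÖ] are not used.

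## 2. Linear models

In this section $(X,T)$ is admissible, $G$ is of type $FP_2$, and $\rho:G\to[[T]]$ is a homomorphism.

Since aperiodic points are dense, each $g\in[[T]]$ has a unique continuous function $c_g:X\to\mathbb Z$ with $gx=T^{c_g(x)}x$. We have $c_{gh}(x)=c_g(hx)+c_h(x)$. Put $C_j(g)=c_g^{-1}(j)$.

### A finitely presented group above $G$

We begin with a standard reduction (compare [BS]). Write $G=F/K$ as in the definition of $FP_2$. Choose finitely many elements of $K$ whose images generate the module $K_{\rm ab}\otimes\Bbbk$, and let $\widetilde G$ be the quotient of $F$ by their normal closure. Then $\widetilde G$ is finitely presented, and $G=\widetilde G/N$ with $N_{\rm ab}\otimes\Bbbk=0$. So $N$ does not map onto $\mathbb Z$, that is,

$$\operatorname{Hom}(N,\mathbb Z)=0.\tag{1}$$

We also regard $\rho$ as a homomorphism on $\widetilde G$.

Call a finite symmetric generating set $S\ni1$ of a group *triangular* if the valid relations $ss'=s''$, with $s,s',s''\in S$, present the group. In a finitely presented group every sufficiently large ball is triangular.

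Fix a triangular set $S\subset\widetilde G$, and an integer $D$ bounding all $|c_{\rho(s)}|$ with $s\in S$. Fix any finite Boolean algebra $\mathcal B$ of clopen subsets of $X$ such that

$$T^kC_j(\rho(s))\in\mathcal B\qquad\text{for all } s\in S,\ j\in\mathbb Z,\ |k|\le D.\tag{2}$$

### The graph

Define a finite directed graph $\Delta$ as follows. Its edges are the atoms of $\mathcal B$, and its vertices are the atoms of the algebra $\mathcal B\cap T\mathcal B$. The edge $e$ goes from the vertex containing $e$ to the vertex containing $Te$. For any $x\in X$, the edges containing the successive points $T^jx$ form a path.

*Every finite path in $\Delta$ extends to a closed path.* Indeed, let $e$ go from $v$ to $v'$, and let $C$ be the union of the vertices reachable from $v'$, including $v'$. Then $TC\subset C$, so $TC=C$ by admissibility. Hence $e\subset T^{-1}v'\subset C$, and $v$ is reachable from $v'$.

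### Models

A *model* over a unital ring $R$ is a right $R$-module $V=\bigoplus_e V_e$, indexed by the edges of $\Delta$, together with an automorphism $W$ such that for every vertex $v$,

$$W\Big(\bigoplus_{e\text{ ends at }v}V_e\Big)=\bigoplus_{e\text{ starts at }v}V_e .$$

For $C\in\mathcal B$, let $P(C)$ be the coordinate projection onto $\bigoplus_{e\subset C}V_e$. If $C$ and $TC$ both lie in $\mathcal B$, then $TC$ is a union of vertices, so

$$WP(C)W^{-1}=P(TC).\tag{3}$$

For $g\in\rho(S)$, put

$$\widehat g=\sum_j W^jP(C_j(g)).$$

**Lemma 1.** *In every model, $s\mapsto\widehat{\rho(s)}$ extends to a homomorphism $\widetilde G\to\operatorname{Aut}_R(V)$.*

*Proof.* Clearly $\widehat 1=1$. If $g,h,gh\in\rho(S)$, then (2) and (3) give

$$\widehat g\,\widehat h=\sum_{i,j}W^iP(C_i(g))W^jP(C_j(h))=\sum_{i,j}W^{i+j}P\big(T^{-j}C_i(g)\cap C_j(h)\big)=\widehat{gh}.$$

So these operators are invertible and satisfy the triangular relations. ∎

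A *permutation model* is a set $\Omega$ with a permutation $\tau$ and a labelling $\ell$ by edges of $\Delta$, such that $\ell(\omega)$ ends where $\ell(\tau\omega)$ starts. The *fibre* over a vertex $v$ is the set of points whose label starts at $v$. There are two basic examples.

- Take $\Omega=X$ and $\tau=T$, and let $\ell(x)$ be the atom containing $x$.
- For a closed path $e_0\cdots e_{n-1}$, take $\Omega=\mathbb Z/n$, $\tau(j)=j+1$ and $\ell(j)=e_j$.

Given a permutation model, let $V$ be the free right $R$-module with basis $(\epsilon_\omega)_{\omega\in\Omega}$, graded by the labels. Write $\epsilon_\omega^*$ for the coordinate functionals. We identify a permutation $\sigma$ with the matrix $\epsilon_\omega\mapsto\epsilon_{\sigma\omega}$.

If an automorphism $U$ of $V$ preserves the span of each fibre, then $W=U\tau$ defines a model. Write $\pi^U$ for the resulting representation of $\widetilde G$. For $U=1$ it comes from an action on $\Omega$, namely

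$$s\cdot\omega=\tau^j\omega,\quad\text{where $j$ is the value of $c_{\rho(s)}$ on $\ell(\omega)$.}$$

For the permutation model $(X,T)$, this action is $\rho$.

Call $U$ *elementary* if it is a finite product of matrices $1+\epsilon_\omega r\epsilon_{\omega'}^*$, where $r\in R$ and $\omega\ne\omega'$ lie in a common fibre.

**Proposition 2.** *For every finite permutation model, every ring $R$ and every elementary $U$ (including $U=1$), the representation $\pi^U$ factors through $G$.*

*Proof.* We first prove a claim for arbitrary permutation models, finite or not.

*Claim: if $N$ acts trivially on $\Omega$, then $\pi^U(N)=1$ for every elementary $U$.*

Replace the coefficients $r_1,\dots,r_d$ in the factors of $U$ by non-commuting variables. Lemma 1 gives a representation $\Pi$ of $\widetilde G$ by column-finite matrices over $\mathbb Z\langle x_1,\dots,x_d\rangle$. Substituting $x_i=r_i$ gives $\pi^U$. Substituting $x_i=0$ gives the permutation representation on $\Omega$.

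Suppose $\Pi(N)\neq1$. Among all monomials occurring in entries of the matrices $\Pi(g)-1$ with $g\in N$, choose one of least degree, together with a matrix position where it occurs. Its degree is positive. We have

$$\Pi(gh)-1=(\Pi(g)-1)+(\Pi(h)-1)+(\Pi(g)-1)(\Pi(h)-1),$$

and for $g,h\in N$ the last term contains only monomials of higher degree. So the coefficient of the chosen monomial in the chosen position is a non-zero homomorphism $N\to\mathbb Z$. This contradicts (1) and proves the Claim.

Now let $(\Omega,\tau,\ell)$ be finite. Each atom of $\mathcal B$ is infinite, so we may identify $\Omega$ with a subset of $X$ in such a way that $\omega\in\ell(\omega)$. For $\omega\in\Omega$, the points $T\omega$ and $\tau\omega$ then lie in the same vertex, namely the end of $\ell(\omega)$.

Vertices are infinite sets. Hence the partial bijection $T\omega\mapsto\tau\omega$ extends to a finitely supported permutation $U_0$ of $X$ that preserves each vertex and is even on each vertex. Since $SL_m(\mathbb Z)=E_m(\mathbb Z)$, the matrix $U_0$ is elementary over $\mathbb Z$.

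The group $N$ acts trivially in the permutation model $(X,T)$. By the Claim it also acts trivially in the permutation model $(X,U_0T)$. The latter contains $(\Omega,\tau)$ as an invariant subset, so $N$ acts trivially on $\Omega$. Applying the Claim to $\Omega$ finishes the proof. ∎

## 3. Proof of Theorem A

We use the Tits alternative [T]: a subgroup of $GL_n(\mathbb C)$ is virtually solvable or contains $F_2$.

**Lemma 3.** *Let $H$ be a countable group. Let $\pi_t:H\to U(n)$, $t\in\mathbb R$, be homomorphisms such that $t\mapsto\pi_t(h)$ is real-analytic for each $h$. Suppose that $\pi_0$ is trivial and that no $\pi_t(H)$ contains $F_2$. Then every $\pi_t(H)$ is abelian.*

*Proof.* For each $h$, the set $\{t:\pi_t(h)=1\}$ is either $\mathbb R$ or countable. So there is $t_0$ with $\ker\pi_{t_0}\subset\ker\pi_t$ for all $t$.

The group $\pi_{t_0}(H)$ is virtually solvable. Its closure is a compact virtually solvable Lie group, whose identity component is therefore a torus, of some finite index $m$.

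Let $g,h\in H$. Then $[g^m,h^m]\in\ker\pi_{t_0}$, so $\pi_t(g)^m$ and $\pi_t(h)^m$ commute for all $t$. For $t$ near $0$, the eigenvalues of $\pi_t(g)$ lie in a neighbourhood of $1$ on which $z\mapsto z^m$ is injective. For such $t$, the matrix $\pi_t(g)$ is a polynomial in $\pi_t(g)^m$, and likewise for $h$. So $\pi_t(g)$ and $\pi_t(h)$ commute for small $t$, and for all $t$ by analyticity. ∎

*Proof of Theorem A.* Suppose that no finite-dimensional unitary image of $G$ contains $F_2$. By Proposition 2, $G$ acts on every finite permutation model. The graph $\Delta$ has finitely many simple cycles. Let $H\le G$ be the finite-index subgroup acting trivially on the models of all of them. We show that $\rho(H)$ is abelian.

**Step 1: $[H,H]$ acts trivially on the model $(\Omega,\tau,\ell)$ of any closed path.**

By repeatedly removing simple cycles from the path, we obtain a permutation $\tau_0$ of $\Omega$ such that $(\Omega,\tau_0,\ell)$ is a disjoint union of models of simple cycles. The permutation $\tau\tau_0^{-1}$ preserves each fibre. After replacing $\Omega$ by two disjoint copies of itself, we may assume that it is even on each fibre.

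Then $\tau\tau_0^{-1}=\exp B$, where $B$ is real, skew-symmetric and block diagonal with respect to the fibres. The blocks of $\exp(tB)$ have determinant one, so $\exp(tB)$ is elementary over $\mathbb R$. By Proposition 2, the models

$$W_t=\exp(tB)\,\tau_0$$

give representations $\pi_t$ of $G$. They depend analytically on $t$.

These representations are orthogonal. Indeed, let $s\in S$ and $C_j=C_j(\rho(s))$. By (2) and (3), $\pi_t(s)$ maps the image of $P(C_j)$ isometrically onto the image of $P(T^jC_j)$. Both $(C_j)_j$ and $(T^jC_j)_j$ are partitions of $X$, so both families of images are orthogonal decompositions of $V$.

Since $W_0=\tau_0$, we have $\pi_0(H)=1$. By Lemma 3, $\pi_1(H)$ is abelian. Since $W_1=\tau$, this proves Step 1.

**Step 2: $\rho([H,H])=1$.**

Let $g\in[H,H]$ be the image of a product of $k$ elements of $S$, and let $x\in X$. The atoms containing $T^jx$, for $|j|\le kD$, form a path. Extend it to a closed path of length $n>2kD$, keeping the atom of $T^jx$ in position $j$.

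Applying the $k$ generators one at a time shows that $g\cdot0=c_{\rho(g)}(x)$ in $\mathbb Z/n$. By Step 1 this is $0$. As $|c_{\rho(g)}(x)|\le kD$, we get $c_{\rho(g)}(x)=0$. Hence $\rho(g)=1$.

So $\rho(G)$ is virtually abelian. The last assertion of the theorem holds because free subgroups of a quotient lift. ∎

## 4. Proof of Theorem B

Let $\rho:G\to[[T]]'$ be surjective, where $(Tx)_j=x_{j+1}$. Since $X$ has no periodic points, after a higher block recoding we may assume that any six consecutive letters of a point of $X$ are distinct.

### Choice of $S$ and $\mathcal B$

Let $\mathrm{Alt}_6$ be the alternating group on $\{0,\dots,5\}$. For a non-empty word $w$, let $[w]$ be the set of points of $X$ in which $w$ begins at coordinate $0$. For $\sigma\in\mathrm{Alt}_6$, let $\sigma_{[w]}$ act as $T^{\sigma(k)-k}$ on $T^k[w]$ for $0\le k\le5$, and trivially elsewhere. Since $\mathrm{Alt}_6$ is perfect, $\sigma_{[w]}\in[[T]]'$.

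The group $[[T]]'$ is perfect [M]. So we can choose the triangular set $S\subset\widetilde G$ to contain:

- a lift of every $\sigma_{[w]}$ with $|w|\le2$;
- a finite generating set $S_0$ of $\widetilde G$, and for each $s\in S_0$ an element $s'\in[\widetilde G,\widetilde G]$ with $\rho(s')=\rho(s)$.

The elements $s$ and $s'$ act identically in every model. Hence *the image of $\widetilde G$ in every model is perfect*.

Let $\mathcal B$ be the algebra of sets depending only on the coordinates in $[-L,L]$, where $L\ge\max(D,5)$ is large enough for (2).

Given a closed path $(e_j)_{j\in\mathbb Z/n}$, let $y_j$ be the central letter of the cylinder $e_j$. Sets depending only on the coordinates in $[-L,L-1]$ belong to $\mathcal B\cap T\mathcal B$. It follows that $e_j$ is the cylinder given by $y_{j-L}\cdots y_{j+L}$. In particular any six consecutive letters of the cyclic word $y$ are distinct, and $n\ge 6$.

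### The representation

The graph $\Delta$ is strongly connected by minimality. It is not a single cycle, since $X$ has no periodic points. Choose a simple cycle $\alpha$ based at a vertex $v$, an edge $e$ not on $\alpha$, and a closed path $\beta$ at $v$ that uses $e$ exactly once.

Choose generators $r_1,\dots,r_m$ of the ring $R$, with $m\ge1$, such that

$$r_1+\dots+r_m=1 .$$

This can be arranged by adding one generator. Take any $M\ge2|\beta|+m|\alpha|+2L$, and form the closed path

$$\gamma=\gamma_0\gamma_1\cdots\gamma_m,\qquad \gamma_i=\alpha^M\beta\,\alpha^i\beta\,\alpha^M .$$

Let $n$ be its length, $\Omega=\mathbb Z/n$ its permutation model, and $y$ its cyclic word. Let $q_i$ be the position where $\gamma_i$ starts, with $q_0=0$ and $q_{m+1}=n$. Put

$$Q=\{q_0,\dots,q_m\},\qquad J_i=[q_i,q_{i+1}),\qquad J_i'=J_i+1 .$$

Each $J_i$ has more than $12M$ elements, and $Q$ lies in the fibre over $v$. Define

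$$\eta=\sum_{i=1}^m\epsilon_{q_i}r_i,\qquad U=1+\eta\,\epsilon_0^*,\qquad W=U\tau .$$

Then $U$ is elementary and $U^{-1}=1-\eta\epsilon_0^*$. By Proposition 2, the group $\Gamma=\pi^U(\widetilde G)$ is a quotient of $G$. We prove that $\Gamma=E_n(R)$. Since $M$ is arbitrarily large, this gives infinitely many $n$.

For $I\subset\Omega$, let $V_I$ be the span of the $\epsilon_j$ with $j\in I$. Note that $UV_I=V_I$ whenever $I$ contains $Q$ or is disjoint from $Q$.

### Step 1: $\Gamma$ contains $\mathrm{Alt}(J_i)$ and $U\,\mathrm{Alt}(J_i')\,U^{-1}$ for $0\le i\le m$

We adapt the commutator argument in Matui's proof of finite generation [M].

Call $I\subset\Omega$ *tame* if the six sets $I+k$, $0\le k\le5$, are pairwise disjoint and each of them contains $Q$ or is disjoint from $Q$. In that case $WV_{I+k}=V_{I+k+1}$ for $0\le k\le4$. For $\sigma\in\mathrm{Alt}_6$, let $\sigma_I$ act as $W^{\sigma(k)-k}$ on $V_{I+k}$ and fix all other basis vectors. The map $\sigma\mapsto\sigma_I$ is a homomorphism.

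Suppose $I$ and $I'$ are tame and lie in a common tame set. Then $I\cap I'$, $I\setminus I'$ and $I'\setminus I$ are tame, and the corresponding operators act on disjoint sets of coordinates. Therefore

$$[\sigma_I,\theta_{I'}]=[\sigma,\theta]_{I\cap I'} .\tag{4}$$

Let $I_w$ be the set of positions at which the word $w$ begins in $y$. The word $y_{q-5}\cdots y_{q+M}$ is the same for all $q\in Q$. Hence $I_w$ and $I_w-1$ are tame whenever $1\le|w|\le M$. We claim that

$$\sigma_{I_w}\in\Gamma\qquad\text{for all }\sigma\in\mathrm{Alt}_6\text{ and }1\le|w|\le M.\tag{5}$$

For $|w|\le2$ this holds because $\sigma_{I_w}=\widehat{\sigma_{[w]}}$. For longer $w$, write $w=aw'$, where $a$ is a letter and $w'$ begins with the letter $b$. Then $I_w=I_{ab}\cap(I_{w'}-1)$, and both of these sets lie in $I_b-1$.

If $\theta\in\mathrm{Alt}_6$ fixes $0$, then $\theta_{I_{w'}-1}=\theta'_{I_{w'}}$, where $\theta'$ is $\theta$ shifted down by one. This element lies in $\Gamma$ by induction. By (4), $[\sigma,\theta]_{I_w}\in\Gamma$ for every $\sigma\in\mathrm{Alt}_6$. These commutators generate a non-trivial normal subgroup of the simple group $\mathrm{Alt}_6$, which proves (5).

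Let $z_j$ denote the $3$-cycle $(j\ \ j{+}1\ \ j{+}2)$ of $\Omega$. The distances between consecutive occurrences of $e$ in $\gamma$ are $|\beta|+i|\alpha|$, once for each $i\le m$, and otherwise $|\beta|+2M|\alpha|$. So the path $\beta\alpha^i\beta$ occurs exactly once in $\gamma$.

Its occurrences correspond to those of a word $w$ in $y$, of length $|\beta\alpha^i\beta|+2L\le M$. Thus $I_w=\{j\}$, where $j=q_i+M|\alpha|-L$ and $[j,j+5]\subset J_i\setminus Q$. By (5), $z_j\in\Gamma$ for this $j$.

Now let $j$ be arbitrary. Put $a=y_j$, $\theta=(0\,1\,2\,3\,4)$ and $I^+=I_a+\{0,1,2\}$. The operators $\theta_{I_a}$ and $W$ agree on $V_{I^+}$, and both map $V_{\Omega\setminus I^+}$ onto $V_{\Omega\setminus(I^++1)}$. So $W^{-1}\theta_{I_a}$ commutes with $z_j$, which gives

$$\theta_{I_a}z_j\theta_{I_a}^{-1}=Wz_jW^{-1}=Uz_{j+1}U^{-1}.$$

Hence $z_j\in\Gamma$ if and only if $Uz_{j+1}U^{-1}\in\Gamma$. If $[j,j+3]\subset J_i$, then the support of $z_{j+1}$ avoids $Q$, so $z_{j+1}$ commutes with $U$.

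Starting from the $3$-cycle found above and moving in both directions, we conclude that $z_j$ and $Uz_{j+1}U^{-1}$ lie in $\Gamma$ whenever $[j,j+2]\subset J_i$. Consecutive $3$-cycles generate the alternating group of an interval, so Step 1 follows.

### Step 2: some transvections

Put $\phi=\epsilon_1^*-\epsilon_2^*$ and $\Omega'=\Omega\setminus\{0,1,2\}$. We show that

$$1+\epsilon_k r\phi\in\Gamma\qquad\text{for all } k\in\Omega',\ r\in R.\tag{6}$$

Let

$$\mathcal M=\{u\in V_{\Omega\setminus\{1,2\}}:\ 1+u\phi\in\Gamma\}.$$

This is an additive group. By conjugation, it is invariant under those elements $\sigma$ and $U\sigma U^{-1}$ from Step 1 for which $\sigma$ fixes $1$ and $2$.

If such a $\sigma$ also fixes $0$, then $U\sigma U^{-1}$ agrees with $\sigma$ on $V_{\Omega'}$. The groups $\mathrm{Alt}(J_i\cap\Omega')$ and $\mathrm{Alt}(J_i'\cap\Omega')$ generate $\mathrm{Alt}(\Omega')$, because their supports form an overlapping chain. So $\mathcal M\cap V_{\Omega'}$ is invariant under $\mathrm{Alt}(\Omega')$. In particular, the additive group

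$$\Lambda=\{r\in R:(\epsilon_j-\epsilon_k)r\in\mathcal M\}$$

does not depend on the choice of distinct $j,k\in\Omega'$.

*Each $r_i$ lies in $\Lambda$.* Let $\sigma_i=(q_i\ \ q_i{-}1\ \ q_i{-}2)\in\mathrm{Alt}(J'_{i-1})$, and put

$$u_i=\eta-\sigma_i\eta=(\epsilon_{q_i}-\epsilon_{q_i-1})r_i.$$

Then $U\sigma_iU^{-1}=(1+u_i\epsilon_0^*)\sigma_i$ lies in $\Gamma$. Conjugating by powers of $z_0\in\Gamma$ shows that $(1+u_i\epsilon_1^*)\sigma_i$ and $(1+u_i\epsilon_2^*)\sigma_i$ lie in $\Gamma$. The first times the inverse of the second is $1+u_i\phi$. So $r_i\in\Lambda$, and summing over $i$ gives $1\in\Lambda$.

*If $r\in\Lambda$, then $\eta r\in\mathcal M$.* Choose $\sigma\in\mathrm{Alt}(J_m')$ with $\sigma(n-1)=0$. Applying $U\sigma U^{-1}$ to $(\epsilon_{n-1}-\epsilon_3)r$ gives $(\epsilon_0+\eta-\epsilon_3)r\in\mathcal M$. Applying $(4\ 0\ 5)\in\mathrm{Alt}(J_0)$ to $(\epsilon_4-\epsilon_3)r$ gives $(\epsilon_0-\epsilon_3)r\in\mathcal M$. The difference is $\eta r$.

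Since $\eta r\in V_{\Omega'}$, it follows that $u_ir=\eta r-\sigma_i\eta r\in\mathcal M$ for $r\in\Lambda$. This says that $r_i\Lambda\subset\Lambda$. As $1\in\Lambda$, we get $\Lambda=R$. Finally, for $k\in\Omega'$ and $r\in R$,

$$\epsilon_kr=\eta r-\sum_{i=1}^m(\epsilon_{q_i}-\epsilon_k)r_ir\in\mathcal M .$$

This proves (6).

### Step 3: $E_n(R)\le\Gamma$

Fix $k\in\Omega'\setminus Q$. In this step all indices $j$ are different from $k$. Let $\mathcal N$ be the set of row vectors $\psi$ such that $\psi\epsilon_k=0$ and $1+\epsilon_kr\psi\in\Gamma$ for all $r\in R$. This is a left $R$-module. It is invariant under right multiplication by elements of $\Gamma$ that fix $\epsilon_k$.

Put $\delta_j=\epsilon_j^*U^{-1}$. Thus $\delta_{q_i}=\epsilon_{q_i}^*-r_i\epsilon_0^*$ for $1\le i\le m$, and $\delta_j=\epsilon_j^*$ for all other $j$. Consider the statements:

- $(a_i)$: the rows $\epsilon_j^*$, $j\in J_i$, are all congruent modulo $\mathcal N$.
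- $(b_i)$: the rows $\delta_j$, $j\in J_i'$, are all congruent modulo $\mathcal N$.

The groups $\mathrm{Alt}(J_i\setminus\{k\})$ and $U\mathrm{Alt}(J_i'\setminus\{k\})U^{-1}$ fix $\epsilon_k$ and permute the respective families $2$-transitively. So each statement holds as soon as it holds for one pair of distinct indices. In particular (6) gives $(a_0)$. Also $(a_i)$ implies $(b_i)$, because $\delta_j=\epsilon_j^*$ on $J_i\cap J_i'$.

Assume $(b_{i-1})$, where $1\le i\le m$, and take $j\in J_{i-1}\cap J'_{i-1}$. Then

$$\psi=\epsilon_{q_i}^*-r_i\epsilon_0^*-\epsilon_j^*\in\mathcal N .$$

If $\sigma\in\mathrm{Alt}(J_i\setminus\{k\})$ moves $q_i$, then $\psi-\psi\sigma=\epsilon_{q_i}^*-\epsilon^*_{\sigma^{-1}q_i}$ lies in $\mathcal N$. This gives $(a_i)$. By induction, all the statements hold.

Let $\kappa_i$ be the common class modulo $\mathcal N$ in $(a_i)$. The statements $(b_i)$ give

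$$\kappa_i-\kappa_{i-1}=r_i\kappa_0\quad(1\le i\le m),\qquad\kappa_m=\kappa_0 .$$

Summing and using $\sum r_i=1$ yields $\kappa_0=0$, and then $\kappa_i=0$ for all $i$.

Thus $1+\epsilon_kr\epsilon_j^*\in\Gamma$ for all $j\ne k$ and $r\in R$. Conjugating by the groups $\mathrm{Alt}(J_i)$ removes the restriction on $k$.

### Step 4: $\Gamma\le E_n(R)$

Let $|j|\le D$. The vectors $W^j\epsilon_k$ and $\tau^j\epsilon_k$ can differ only if the walk from $k$ to $k+j$ meets $0$. In that case their difference is $0$ or $\pm\tau^l\eta$ with $|l|\le D$.

Let $s\in S$, and let $p_s$ be the permutation by which $s$ acts on $\Omega$. It follows that the non-zero entries of $\pi^U(s)p_s^{-1}-1$ have column index within $2D$ of $0$, and row index within $D$ of $\{q_1,\dots,q_m\}$. These two index sets are disjoint, so $\pi^U(s)p_s^{-1}\in E_n(R)$.

Hence $\Gamma\le E_n(R)\,\mathrm{Sym}(\Omega)$. The group $E_n(R)$ is normalised by all permutation matrices and contains the even ones, so it has index at most $2$ in this product. Since $\Gamma$ is perfect, $\Gamma\le E_n(R)$. Therefore $\Gamma=E_n(R)$.

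### The consequences

For $R=\mathbb Z$ we obtain $SL_n(\mathbb Z)$.

Every countable group embeds in a finitely generated non-abelian simple group $\Sigma$ (Hall [H]). Take $R=\mathbb Z\Sigma$. Since $\Sigma$ is perfect, Whitehead's lemma shows that $g\mapsto\operatorname{diag}(g,1,\dots,1)$ embeds $\Sigma$ in $E_n(R)$. Finally, $E_n(R)$ has property (T) for every finitely generated unital ring $R$ and every $n\ge3$ (Ershov–Jaikin-Zapirain [EJ]). ∎

## 5. Proof of Theorem C

As in [DFG], we perturb the lengths of the intervals to rational values. In the spirit of Haken's normal surface theory, we then write each integer solution as a sum of finitely many basic ones. The next lemma lets us deform such a sum into a direct sum of representations. Its $2\times2$ block is Yang's solution of the Yang–Baxter equation [Y], and its polynomials are the numerators of the Takenaka–Malmquist bases.

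**Lemma 4.** *Let $u,v$ range over pairs of words in the positive integers that are rearrangements of each other. There are unitary matrices $Y_t(v,u)$ of size $|u|$, real-analytic in $t\in\mathbb R$, with the following properties.*

1. *$Y_t(w,v)Y_t(v,u)=Y_t(w,u)$.*
2. *$Y_t(vv',uu')=Y_t(v,u)\oplus Y_t(v',u')$ whenever the right side is defined.*
3. *$Y_0(v,u)$ is the permutation matrix sending the $j$-th occurrence of each letter in $u$ to its $j$-th occurrence in $v$.*
4. *$Y_t(v,u)\to1$ as $t\to\infty$.*

*Proof.* Write $\mathrm i=\sqrt{-1}$. For $u=a_1\cdots a_k$ and $1\le j\le k$, define a polynomial in $z$ over the field $\mathbb C(t)$ by

$$f_j^u=\prod_{l<j}(z-a_l-\mathrm it)\prod_{l>j}(z-a_l+\mathrm it).$$

These form a basis of the polynomials of degree less than $k$. Indeed, suppose a linear relation among them has first non-zero coefficient $c_j$. Dividing by $\prod_{l<j}(z-a_l-\mathrm it)$ and setting $z=a_j+\mathrm it$ gives $c_j\prod_{l>j}(a_j-a_l+2\mathrm it)=0$, which is impossible.

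Define $Y_t(v,u)$ by $f^u_j=\sum_lY_t(v,u)_{lj}f^v_l$. Property 1 is immediate.

The basis for $uu'$ consists of the basis for $u$ multiplied by $\prod_{a\text{ in }u'}(z-a+\mathrm it)$, followed by the basis for $u'$ multiplied by $\prod_{a\text{ in }u}(z-a-\mathrm it)$. These factors do not change when $u$ and $u'$ are rearranged. This gives property 2.

For distinct letters $a,b$, direct computation gives

$$Y_t(ba,ab)=\frac1{b-a+2\mathrm it}\begin{pmatrix}2\mathrm it&b-a\\ b-a&2\mathrm it\end{pmatrix}.$$

For real $t$ this matrix is analytic and unitary. It is the transposition at $t=0$ and tends to the identity as $t\to\infty$.

Any rearrangement is reached by swapping adjacent distinct letters, and such swaps preserve the relative order of equal letters. So properties 1 and 2 give the remaining assertions. ∎

*Proof of Theorem C.* Suppose that no finite-dimensional unitary image of $G$ contains $F_2$. Let $S\subset G$ be triangular, and let $G$ act on $[0,1)$ through $\rho$. All intervals are of the form $[x,x')$.

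**Weights.** Choose a finite set $Z\subset[0,1]$ with the following property. For all $s,s'\in S$, there is a partition of $[0,1)$ into intervals $J$ such that:

- $s'$ is a translation on $J$, and $s$ is a translation on $s'J$;
- $J$, $s'J$ and $ss'J$ are *$Z$-intervals*, meaning that their endpoints lie in $Z$.

Call this the partition for $(s,s')$.

Let $\mathcal J_s$ be the set of $Z$-intervals that $s$ translates onto $Z$-intervals. These cover $[0,1)$. If two of them overlap, the pieces into which they cut each other also belong to $\mathcal J_s$. So the minimal members of $\mathcal J_s$ partition $[0,1)$, and every member is a union of minimal ones.

A *weight* $\lambda$ assigns a non-negative number to each minimal $Z$-interval, is extended additively, and satisfies $\lambda(sJ)=\lambda(J)$ for all $s\in S$ and $J\in\mathcal J_s$. The weights form a rational polyhedral cone containing the ordinary length $\lambda_*$. Rational weights are dense in this cone. By Gordan's lemma, the monoid of integer weights has a finite generating set $\mathcal F$.

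For a $Z$-interval $J=[z,z')$, put $J^\lambda=\big[\lambda([0,z)),\lambda([0,z'))\big)$. Let $\rho_\lambda(s)$ translate $J^\lambda$ onto $(sJ)^\lambda$ for each minimal $J\in\mathcal J_s$. The same formula then holds for all $J\in\mathcal J_s$. A relation $ss'=s''$ therefore holds on $J^\lambda$ for each $J$ in the partition for $(s,s')$. So $\rho_\lambda$ is an action of $G$ on $[0,1)^\lambda$, and $\rho_{\lambda_*}=\rho$.

If $\lambda$ is an integer weight, then $\rho_\lambda$ permutes the unit intervals $[j,j+1)$ by translations. Let $H$ be the intersection of the kernels of the $\rho_\mu$ with $\mu\in\mathcal F$. It has finite index in $G$.

**The group $\rho_\lambda(H)$ is abelian for every integer weight $\lambda$.** Write $\lambda=\mu_1+\dots+\mu_r$ with $\mu_a\in\mathcal F$. For a minimal $Z$-interval $J$, define the word

$$u(J)=1^{\mu_1(J)}\,2^{\mu_2(J)}\cdots r^{\mu_r(J)},$$

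where exponents denote repetition. Extend $u$ to all $Z$-intervals by concatenation from left to right. The positions of $u(J)$ correspond to the unit intervals of $J^\lambda$. For $J\in\mathcal J_s$, the word $u(sJ)$ is a rearrangement of $u(J)$, because each $\mu_a$ is a weight.

Consider the Hilbert space with orthonormal basis the unit intervals of $[0,1)^\lambda$. For each minimal $J\in\mathcal J_s$, let $\pi_t(s)$ map the coordinates of $J^\lambda$ to those of $(sJ)^\lambda$ by the matrix $Y_t(u(sJ),u(J))$. By Lemma 4(2), the same formula holds for every $J\in\mathcal J_s$.

By Lemma 4(1), applied on the partition for $(s,s')$, the triangular relations hold. So $\pi_t$ is an analytic family of unitary representations of $G$.

By Lemma 4(3), $\pi_0$ is the direct sum of the permutation representations given by $\rho_{\mu_1},\dots,\rho_{\mu_r}$. Hence $\pi_0(H)=1$, and Lemma 3 shows that every $\pi_t(H)$ is abelian. By Lemma 4(4), $\pi_t$ converges as $t\to\infty$ to the permutation representation given by $\rho_\lambda$. So $\rho_\lambda(H)$ is abelian.

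**Conclusion.** By scaling, $\rho_\lambda(H)$ is abelian for every rational weight $\lambda$. Let $g=s_k\cdots s_1\in[H,H]$, with $s_j\in S$. For all but finitely many $x\in[0,1)$, none of the points $s_j\cdots s_1x$, $0\le j\le k$, lies in $Z$.

For such $x$, the map $\lambda\mapsto\rho_\lambda(g)x$ is defined near $\lambda_*$ and continuous at $\lambda_*$. It equals $x$ at rational weights, so $\rho(g)x=x$. An interval exchange fixing all but finitely many points is the identity. Hence $\rho(H)$ is abelian, and $\rho(G)$ is virtually abelian. ∎
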